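\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{A sharp bound for Zariski pairs of irreducible curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the embedded topology of an irreducible plane curve with abelian fundamental group is determined by its combinatorics, provided that three explicit inequalities hold. It follows that there is no Zariski pair of irreducible curves of degree $d\ge 18$ with total Milnor number less than $d^2/3$. This bound is optimal, as Zariski's sextics and their pull-backs attain it. For curves with nodes and cusps, of degree at least $64$ and genus at least $3$, every Zariski pair involves a non-abelian group. We also show that the disconnected or reducible families found by Artal, Cogolludo and Mart\'in-Morales (in degree at least $12$) and by Greuel, Lossen and Shustin each contain a single topological type.
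\end{abstract}

\maketitle

\section*{Introduction}

Zariski~\cite{Zar} discovered that two plane curves with the same degree and the same singularities can be embedded differently in $\CP^2$. His curves are irreducible sextics with six cusps, and the fundamental groups of their complements are $\ZZ/2*\ZZ/3$ and $\ZZ/6$. Since Artal~\cite{Art}, two curves with the same combinatorics and different embedded topologies are said to form a \emph{Zariski pair}. The central problem of the subject is to decide when the combinatorics determines the embedding.

The fundamental group is not the only obstruction. The linking invariant of Guerville-Ball\'e and Meilhan~\cite{GM} detects Zariski pairs whose groups are isomorphic~\cite{GS}, and even abelian~\cite{ACM}. It does so for curves with very few singularities, such as a smooth curve with three tangent lines. But it measures how one subcurve links another, so it is void for an irreducible curve. One is led to ask whether an irreducible curve with abelian group can hide any topological information. This does happen for some sextics with maximal total Milnor number, by results of Shimada~\cite{Shi} and Degtyarev~\cite{Deg}.

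Less is known in the positive direction. Degtyarev~\cite{Deg} showed that, for an irreducible curve with abelian group, the combinatorics determines the homotopy type of the complement. To our knowledge, the general criteria for uniqueness of the embedding all proceed by showing that the equisingular family is connected, see for instance~\cite{GLS}. They do not apply to the reducible families of curves with abelian group found in~\cite{GLS} and~\cite{ACM}. Ren and Shustin~\cite{RS} recently recorded as open whether these families contain one topological type or several.\\

In this paper we show that nothing is hidden, outside an explicit extremal range. Theorem~\ref{thm:main} states that \emph{two irreducible curves with abelian groups and the same combinatorics are topologically isotopic in $\CP^2$}, as soon as this combinatorics satisfies three inequalities. The singularities are arbitrary. The main consequence does not mention the fundamental group (Theorem~\ref{thm:third}):

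\begin{quote}
\emph{An irreducible curve of degree $d\ge18$ with total Milnor number less than $d^2/3$ is determined, up to topological isotopy, by its combinatorics.}
\end{quote}

Zariski's sextics have total Milnor number $12=6^2/3$, and there are Zariski pairs with total Milnor number $d^2/3$ in every degree divisible by $6$. His example therefore sits exactly at the threshold.

We give three further applications. For curves with nodes and cusps, of degree at least $64$ and genus at least $3$, the inequalities always hold. The cuspidal curves of~\cite{GLS} with given degree and number of cusps are all isotopic. So are the curves of~\cite{ACM} of any given degree at least $12$, although the linking invariant separates their components once three lines are added. Isotopic curves in different components of an equisingular family were known before from special constructions, namely from Manetti surfaces~\cite[Cor.~4.1]{Cat}; see also~\cite{RS} for pairs of complex conjugate curves.\\

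The proof can be outlined as follows. We first identify neighbourhoods of the two curves in such a way that Kreck's modified surgery~\cite{Kre} applies. The exteriors then become diffeomorphic after adding copies of $S^2\times S^2$, and it remains to cancel these copies. This scheme is due to Hambleton and Kreck~\cite{HK}, whose algebra goes back to Bass~\cite{Bas}. It was applied to smooth surfaces with cyclic group in~\cite{HK,LW,Sun}.

The cancellation theorem of~\cite{HK} requires the manifold to have a summand $S^2\times S^2$ already. The exterior of an irreducible curve never has one, since its ordinary intersection form is zero. We work instead with the equivariant form divided by $t-1$, where $t$ is a meridian. A related device appears in the work of Conway and Powell~\cite{CP} on surfaces with infinite cyclic group. We find an isotropic submodule for this form by a local-global argument, and we show that it can replace the missing summand.

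The results are topological: we do not claim that the isotopies are smooth.\\

\noindent\textbf{Convention.}
Curves are reduced and complex. Homology has integer coefficients unless otherwise stated. Two curves are \emph{isotopic} if one is sent to the other by a homeomorphism of $\CP^2$ isotopic to the identity.

\section{The classification theorem}

\subsection{Preliminaries}

Let $\C\subset\CP^2$ be an irreducible curve of degree $d$ and geometric genus $g$. Its \emph{combinatorics} consists of $d$ and the topological types of its singular points. We call $\C$ \emph{abelian} if $\pi_1(\CP^2\setminus\C)$ is abelian. This group is then $\pi=\langle t\mid t^d\rangle$, with $t$ a meridian. Smooth curves of the same degree are isotopic, so we assume that $\C$ is singular.

For a singular point $P$, let $\mu_P$ be the Milnor number, $\delta_P$ the delta invariant and $r_P$ the number of branches, so that $\mu_P=2\delta_P-r_P+1$. We write $\mu(\C)=\sum_P\mu_P$ and
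\[
\chi=\chi(\CP^2\setminus\C)=d^2-3d+3-\mu(\C).
\]
Let $V_P$ be a Seifert matrix of the Milnor fibre of $P$, with the sign for which a node gives $(-1)$. We attach two kinds of numbers to it.
\begin{itemize}
\item For $0<k<d$ and $\zeta=e^{2\pi ik/d}$, let $n_P^+(k)$, $n_P^-(k)$, $n_P^0(k)$ be the numbers of positive, negative and zero eigenvalues of the Levine--Tristram form $(1-\zeta)V_P+(1-\bar\zeta)V_P^{T}$. Their sum is $\mu_P$.
\item Let $\nu_P$ be the largest nullity of $V_P-\zeta V_P^T$, over all fields $\KK$ and all $\zeta\in\KK\setminus\{0,1\}$.
\end{itemize}
Clearly $\nu_P\le\mu_P$, and $\nu_P=0$ for a node. If the link of $P$ is a torus knot, its Alexander module is cyclic, so $\nu_P\le1$. We set
\begin{align*}
b_+(k)&=\binom{d-1}{2}+1-k(d-k)-\sum_P\big(n_P^+(k)+n_P^0(k)\big),\\
b_-(k)&=\binom{d-1}{2}+k(d-k)-\sum_P\big(n_P^-(k)+n_P^0(k)\big).
\end{align*}

\begin{de}\label{def:flexible}
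The combinatorics of $\C$ is \emph{flexible} if
\begin{enumerate}
\item[(F1)] $g\ge3$,
\item[(F2)] $\chi-\sum_P\nu_P\ge5$,
\item[(F3)] $b_+(k)\ge2$ and $b_-(k)\ge2$ for all $0<k<d$.
\end{enumerate}
\end{de}

\begin{thm}\label{thm:main}
Two irreducible abelian curves with the same flexible combinatorics are isotopic.
\end{thm}

\begin{rmk}
By Proposition~\ref{prop:form} below, every abelian curve satisfies $b_\pm(k)\ge0$. So (F3) only excludes curves which are within $1$ of violating this necessary condition. Some hypothesis is needed, because of the Zariski pairs of abelian sextics in~\cite{Shi,Deg}. These have $b_-(3)=0$.
\end{rmk}

We now fix the notation for the proof. Let $B_P$ be a Milnor ball at $P$, and let $\Sigma$ be the part of $\C$ outside the interiors of these balls. It is a connected surface of genus $g$ with boundary. The union
\[
N=(\Sigma\times D^2)\cup\bigcup_PB_P
\]
is a regular neighbourhood of $\C$. Let $X$ be the closure of its complement. Their common boundary is
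\[
M=(\Sigma\times S^1)\cup\bigcup_PM_P,
\]
where $M_P$ is the exterior of the link of $P$ in $\partial B_P$. Gluing to $\Sigma$ a Milnor fibre in each $B_P$, we obtain a closed smooth surface $S\subset N$ homologous to $\C$. The same objects for a second curve $\C'$ are denoted with a prime.

\subsection{The stable classification}

Call \emph{$d$-structure} on an oriented manifold a $\Spin^c$ structure together with a nowhere vanishing section of the $d$-th power of its determinant line bundle. Let $\s$ be the $\Spin^c$ structure of $\CP^2$ with determinant $L=\mathcal O(1)$, and let $F$ be an equation of $\C$. Then $(\s,F)$ is a $d$-structure on $X$, and on $M$.

A diffeomorphism $h:N\to N'$ is \emph{admissible} if it preserves the orientation, sends the balls to the balls, and restricts to an isomorphism of disc bundles over an orientation-preserving diffeomorphism $\Sigma\to\Sigma'$. Since $(B_P,\C\cap B_P)$ is a cone, the restriction $h|_M$ then extends to a homeomorphism $(N,\C)\to(N',\C')$.

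\begin{propo}\label{prop:boundary}
If $\C$ and $\C'$ are irreducible with the same combinatorics, there is an admissible $h$ such that $h|_M$ preserves the $d$-structures up to isomorphism and homotopy.
\end{propo}

\begin{proof}
The oriented links of corresponding singular points are isotopic, which defines $h$ on the balls. The surfaces $\Sigma$ and $\Sigma'$ have the same genus, so $h$ extends over $\Sigma$. It extends over the normal bundle, because the Euler numbers relative to the Seifert framings both equal $d^2$. So an admissible $h$ exists, and we will correct it.

\emph{The obstruction.} The group $\HH^2(N)$ is infinite cyclic and $L$ has degree $d$ on both curves. Hence $h^*\s'\simeq\s$ on $N$. Given such an isomorphism, the ratio $h^*F'/F$ is a map $M\to\CC^*$ of degree zero on the meridians. The map $\HH_1(M)\to\HH_1(N)$ is onto, with kernel generated by a meridian, so this ratio defines a class in $\HH^1(N)$. The isomorphism can be changed by any map $N\to S^1$. Such a map acts on $L$ by its square, and on $L^d$ by its $2d$-th power. We thus get a well-defined class
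\[
o(h)\in G=\HH^1(N)/2d\,\HH^1(N),
\]
and we have to achieve $o(h)=0$. The $d$-th roots of $F$ define a class $\rho\in\HH^1(M;\ZZ/d)$. Up to a sign, $\rho$ is $1$ on a meridian and $o(h)\equiv h^*\rho'-\rho$ modulo $d$.

\emph{Twisting the normal bundle.} For $u:(\Sigma,\partial\Sigma)\to(S^1,1)$, let $\tau_u:N\to N$ rotate the fibres of $\Sigma\times D^2$ by $u$ and fix the balls. It acts trivially on $\HH^1(N)$. So $o(h\tau_u)=o(h)+o(\tau_u)$, and the classes $o(\tau_u)$ form a subgroup $G_0$ of $G$. Modulo $d$, the class $o(\tau_u)$ is $\pm$ the image of $u$ under the surjection $\HH^1(\Sigma,\partial\Sigma)\to\HH^1(N)$. Therefore $G_0+dG=G$.

If $d$ is even, every prime factor of $2d$ divides $d$, so $G_0=G$ and we are done. If $d$ is odd, then $G_0\supset2G$, and it is enough to achieve $o(h)\equiv0$ modulo $2$.

\emph{The case of odd degree.} Now $F$ provides a square root of $L$ on $X$, and turns $\s$ into a spin structure. The class $o(h)$ modulo $2$ is the difference of the two resulting spin structures on $M$.

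The surface $S$ is characteristic, so its complement has a spin structure which does not extend across $S$. It agrees with the previous one on $X$, as $\HH^1(X;\ZZ/2)=0$. It induces a quadratic refinement $q$ of the intersection form on $\HH_1(S;\ZZ/2)$, whose Arf invariant is $(d^2-1)/8$ modulo $2$, see~\cite{FK,KT}. The same holds for the surface $h(S)\subset N'$, with a form $q'$. The two spin structures on $N\setminus S$ agree on a meridian of $S$. So they differ by a class of $\HH^1(N;\ZZ/2)$, which is $o(h)$ modulo $2$. It follows that
\[
h^*q'=q+o(h)|_S .
\]
The class $o(h)$ comes from $\HH^1(\Sigma,\partial\Sigma;\ZZ/2)\simeq\HH_1(\Sigma;\ZZ/2)$. Hence there is a simple closed curve $\gamma\subset\Sigma$ with $h^*q'(x)=q(x)+x\cdot\gamma$ for all $x$. The Arf invariants of these two forms differ by $q(\gamma)$, so $q(\gamma)=0$. The Dehn twist $T$ along $\gamma$ then satisfies
\[
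q(Tx)=q\big(x+(x\cdot\gamma)\gamma\big)=q(x)+x\cdot\gamma=h^*q'(x).
\]
Extend $T$ to $N$, as a product on $\Sigma\times D^2$ and as the identity on the balls. Then $o(hT^{-1})$ vanishes modulo $2$ on $S$. It vanishes modulo $2$ on $N$, because $\HH_1(S)\to\HH_1(N)$ is onto.
\end{proof}

\begin{rmk}
The twists $\tau_u$ change the class of a cycle by meridians of the component on which it lies. For an irreducible curve these generate $\HH_1(X)$. For a reducible one they do not, and the remaining information contains the linking invariant of~\cite{GM}.
\end{rmk}

\begin{propo}\label{prop:stable}
If moreover $\C$ and $\C'$ are abelian, then for some $\ell\ge0$ the map $h|_M$ extends to a diffeomorphism
$X\,\#\,\ell(S^2\times S^2)\to X'\,\#\,\ell(S^2\times S^2)$.
\end{propo}

\begin{proof}
The classifying space $B$ of $d$-structures is a circle bundle over $B\Spin^c$, with $\pi_1(B)=\pi$ and $\pi_2(B)=0$. As the curves are abelian, the $d$-structures of $X$ and $X'$ are $2$-connected maps to $B$, that is, normal $1$-smoothings. They agree on the boundary, and $X$, $X'$ have the same Euler characteristic. By Kreck's theorem~\cite[Thm.~2]{Kre}, the conclusion holds if the closed manifold $X\cup_h-X'$ is zero in the bordism group $\Omega_4(B)$.

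The circle bundle gives an exact Gysin sequence
\[
\Omega\longrightarrow\Omega_4(B)\longrightarrow\Omega_4^{\Spin^c}.
\]
Here $\Omega$ is the bordism group of $3$-manifolds $Y$ with a line bundle $L$ and a spin structure on $TY\oplus L\oplus L^d$. It is $\Omega_3^{\Spin}(\CP^\infty)$ for $d$ odd and $\Omega_3^{\Spin^c}$ for $d$ even, and both groups are zero. The group $\Omega_4^{\Spin^c}$ is detected by the signature and by $c_1(L)^2$. For $X\cup_h-X'$, the class $c_1(L)$ is torsion, and the signature is zero by Novikov additivity.
\end{proof}

\subsection{The intersection form}

From now on $\C$ is abelian. We set
\[
\Lambda=\ZZ[\pi],\qquad \varpi=t-1,\qquad I=\varpi\Lambda,\qquad R=\Lambda/(1+t+\dots+t^{d-1}),
\]
with the involution $\bar t=t^{-1}$. Multiplication by $\varpi$ is an isomorphism $R\to I$. The ring $R$ is an order in the product of the fields $\QQ(\zeta)$, where $\zeta$ runs over the nontrivial $d$-th roots of unity up to conjugacy. A maximal ideal of $R$ is called \emph{ordinary} if it does not contain $\varpi$. The other ones are the ideals $(p,\varpi)$, with $p$ a prime dividing $d$.

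Let $\widetilde X$ be the universal cover and let $H=\pi_2(X)=\HH_2(\widetilde X)$. It carries the Hermitian intersection form $\lambda:H\times H\to\Lambda$, taken linear in the first variable.

The map $\HH_2(X)\to\HH_2(\CP^2)$ is zero, since a class in its image has zero intersection with $\C$. This has two consequences. First, the ordinary intersection form of $X$ vanishes, so $\lambda$ takes its values in $I$. We may thus write
\[
\lambda=\varpi\,\theta,\qquad \theta:H\times H\to R .
\]
Second, $w_2$ vanishes on $H$, so $\lambda(x,x)=c+\bar c$ for some $c\in\Lambda$. Applying the augmentation shows that $c\in I$. With $\eta=\bar\varpi/\varpi=-t^{-1}$, we obtain
\begin{equation}\label{eq:even}
\theta(y,x)=\eta\,\overline{\theta(x,y)},\qquad \theta(x,x)\in\{z+\eta\bar z\mid z\in R\}.
\end{equation}
The \emph{rank of $\theta$ at $\m$} is the rank over $R/\m$ of its Gram matrix on a set of generators of $H$.

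\begin{propo}\label{prop:form}
\mbox{}
\begin{enumerate}
\item At an ordinary ideal, $\theta$ has rank at least $\chi-\sum_P\nu_P$.
\item At any other maximal ideal, $\theta$ has rank at least $2g$.
\item For $t=e^{2\pi ik/d}$ with $0<k<d$, the form $\lambda$ has $b_+(k)$ positive and $b_-(k)$ negative eigenvalues.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\KK$ be a field, and let $\KK_\zeta$ be the module on which $t$ acts by a $d$-th root of unity $\zeta\ne1$. All the groups $\HH_i(\pi;\KK_\zeta)$ vanish. Hence $\HH_0$ and $\HH_1$ of $X$ with coefficients in $\KK_\zeta$ vanish, and $H\otimes\KK_\zeta\to\HH_2(X;\KK_\zeta)$ is onto. As $\CP^2\setminus\C$ is affine, $X$ has the homotopy type of a $2$-complex. So $\HH_2(X;\KK_\zeta)$ has dimension $\chi$. By the exact sequence of $(X,M)$, the intersection pairing on it has nullity $\dim\HH_1(M;\KK_\zeta)$.

A meridian acts nontrivially on $\KK_\zeta$, so $\Sigma\times S^1$ and its boundary tori are acyclic. Therefore $\HH_1(M;\KK_\zeta)=\bigoplus_P\HH_1(M_P;\KK_\zeta)$, and the dimension of each summand is the nullity of $V_P-\zeta V_P^T$. This proves (1).

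For (3), the dimension is $\chi$ and the nullity is $\sum_Pn_P^0(k)$, so it remains to find the signature. Consider the $d$-fold cyclic cover of $\CP^2$ branched along $S$. By Rokhlin's formula~\cite{Rok}, its $\zeta$-eigenspace has signature $1-2k(d-k)$. The part above $B_P$ contributes $n_P^+(k)-n_P^-(k)$, see~\cite{Vir}. The remaining part is $\widetilde X\cup(\Sigma\times D^2)$, which has the same $\zeta$-eigenspace as $\widetilde X$. By Novikov additivity, the signature of $\lambda$ is
\[
1-2k(d-k)-\sum_P\big(n_P^+(k)-n_P^-(k)\big).
\]
Since $d^2-3d+3=2\binom{d-1}{2}+1$, this gives (3).

For (2), let $\gamma$ be a simple closed curve in $\Sigma$. Push it into $\Sigma\times S^1$ so that it becomes trivial in $\pi$, and lift it to $\partial\widetilde X$. The lift $\widetilde\gamma$ bounds a chain $D_\gamma$ in $\widetilde X$. Moreover $t\widetilde\gamma-\widetilde\gamma$ bounds an annulus $A_\gamma\subset\partial\widetilde X$, which projects onto the torus $\gamma\times S^1$ with degree $\pm1$. So $x_\gamma=\varpi D_\gamma-A_\gamma$ is a cycle, whose image in $\HH_2(\widetilde X,\partial\widetilde X)$ is $\varpi D_\gamma$.

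For two curves $\gamma,\gamma'$, it follows that $\theta(x_\gamma,x_{\gamma'})$ is the equivariant intersection number of $D_\gamma$ with $x_{\gamma'}$. Modulo $\varpi$, this is the intersection number in $X$ of the image of $D_\gamma$ with the torus $\gamma'\times S^1$. It equals $\gamma\cdot\gamma'$, up to a sign independent of the curves. The intersection form of $\Sigma$ has rank $2g$ over every field, and (2) follows.
\end{proof}

\section{Cancellation}

In this section $\C$ is abelian with flexible combinatorics. By Proposition~\ref{prop:form}, $\theta$ has rank at least $5$ at every maximal ideal of $R$, and $\lambda$ has at least two eigenvalues of each sign at every nontrivial character.

\subsection{Algebraic part}

Let $\overline H$ be the quotient of $H$ by the radical of $\lambda$. It is a finitely generated $R$-module without $\ZZ$-torsion. For an $R$-module $W$, let $W^\vee$ be the module of antilinear maps $W\to R$.

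\begin{propo}\label{prop:isotropic}
There is a totally isotropic submodule $W\subset\overline H$, projective of rank $2$, such that the map
$\alpha:H\to W^\vee$, $x\mapsto\theta(x,\cdot)$, is onto.
\end{propo}

\begin{proof}
\emph{Local solutions.} By~\eqref{eq:even}, the Gram matrix of $\theta$ on a set of generators can be written $\Psi+\eta\overline\Psi^T$, with $\Psi$ triangular. So $\theta$ is the polarization of an $\eta$-quadratic form $\Psi$ on a free module mapping onto $\overline H$.

Fix a prime $p$. The ring $R_p=R\otimes\ZZ_p$ is complete and semilocal. Modulo its Jacobson radical, $\Psi$ becomes a product of forms over finite fields. Each one is quadratic, alternating or Hermitian, or is a bilinear pairing between two factors exchanged by the involution. In each case, a form whose polarization has rank at least $5$ contains two orthogonal hyperbolic planes. By Hensel's lemma for quadratic forms~\cite{Wal2}, a nonsingular form on a free $R_p$-module is hyperbolic if its reduction is. Hence there are $u_1,u_2,v_1,v_2\in\overline H_p=\overline H\otimes\ZZ_p$ with
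\begin{equation}\label{eq:local}
\theta(u_i,u_j)=0\quad\text{for all }i,j,\qquad \big(\theta(v_i,u_j)\big)_{i,j}=\mathrm{Id}.
\end{equation}

\emph{A rational solution.} On $\overline H\otimes\QQ$, the form $\lambda$ is a product of nondegenerate forms of dimension at least $5$ over the fields $\QQ(\zeta)$. They are Hermitian, or symmetric if $\zeta=-1$. Each has Witt index at least $2$ at all finite places by~\eqref{eq:local}, and at all real places by (F3). By the theorems of Hasse--Minkowski and Landherr~\cite{Sch}, each has Witt index at least $2$. Its variety of totally isotropic planes is thus a projective homogeneous variety with a rational point. Such a variety contains a dense affine space, and so satisfies weak approximation.

Call $p$ \emph{bad} if it divides $d$, or if $\theta$ is not perfect on $\overline H_p$. There are finitely many bad primes. Choose a totally isotropic submodule $W_\QQ\subset\overline H\otimes\QQ$, free of rank $2$ over $R\otimes\QQ$, which at each bad prime is close to the span of $u_1,u_2$. Set $W=W_\QQ\cap\overline H$.

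\emph{Integrality.} It is enough to check, for each $p$, that $W_p$ is free of rank $2$ and that $\overline H_p\to W_p^\vee$ is onto. If $p$ is bad, $W_p$ contains vectors $u_1',u_2'$ close to $u_1,u_2$, so the matrix $(\theta(v_i,u'_j))$ is invertible over $R_p$. Pairing with $v_1,v_2$ shows that $u_1',u_2'$ is a basis of $W_p$, and gives the surjectivity. If $p$ is not bad, $R_p$ is a product of discrete valuation rings. The saturated submodule $W_p$ is then a direct summand of $\overline H_p$, and we conclude because $\theta$ is perfect.
\end{proof}

Let $H_0$ be the orthogonal sum of $H$ and any number of hyperbolic planes over $\Lambda$. Add one more plane, with basis $e,f$ such that $\lambda(e,e)=\lambda(f,f)=0$ and $\lambda(e,f)=1$. We write $(m,a,b)$ for the vector $m+ae+bf$, with $m\in H_0$.

Call $(w,c)\in H_0\times\Lambda$ a \emph{parameter} if $c+\bar c=\lambda(w,w)$. Every $w$ is part of a parameter, and if $(w,c)$ is a parameter then so is $(rw,r\bar rc)$ for $r\in\Lambda$. Each parameter defines two isometries, the \emph{transvections}
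\begin{align*}
E_e(w,c)&:(m,a,b)\longmapsto\big(m+bw,\ a-\lambda(m,w)-bc,\ b\big),\\
E_f(w,c)&:(m,a,b)\longmapsto\big(m+aw,\ a,\ b-\lambda(m,w)-ac\big).
\end{align*}
The vector $(m,a,b)$ is \emph{unimodular} if $a$, $b$ and $\lambda(m,H_0)$ generate the unit ideal. Transvections preserve this property. We regard maximal ideals of $R$ also as ideals of $\Lambda$.

\begin{lem}\label{lem:avoid}
Let $(m,a,b)$ be unimodular, and let $\cS$ be a finite set of ordinary ideals, stable under the involution. After applying transvections $E_e(w,c)$ with $w\in IH_0$ and $c\in I$, we can assume that $a$ lies in no ideal of $\cS$. The same holds for $E_f$ and $b$.
\end{lem}

\begin{proof}
Let $\m\in\cS$ contain $a$. It suffices to move $a$ out of $\m$ without moving it into another ideal of $\cS$. We may replace any parameter $(w,c)$ by $(rw,r\bar rc)$, where $r\equiv1$ modulo $\m$ and $\overline\m$, and $r$ lies in $I$ and in the other ideals of $\cS$. So only $\m$ and $\overline\m$ have to be considered.

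Suppose that $\m=\overline\m$. We need a parameter with $\lambda(m,w)+bc\notin\m$. If $b\in\m$, unimodularity provides one. Suppose that $b\notin\m$ and that there is none. Comparing the parameters $(w,c)$, $(w',c')$ and $(w+w',c+c'+\lambda(w,w'))$, we find $\lambda(w,w')\in\m$ for all $w,w'$. This contradicts the lower bound on the rank at $\m$.

Suppose that $\m\ne\overline\m$. If $\lambda(m,w)\notin\m$ for some $w$, use $(rw,r\bar rc)$ with $r\in\m\setminus\overline\m$. This changes $a$ modulo $\m$ and not modulo $\overline\m$. Otherwise $b\notin\m$, and we use $(0,r-\bar r)$ with $r\in\overline\m\setminus\m$. Any such $r$ moves $a$ out of $\m$. If $a\notin\overline\m$, at most one residue of $r$ modulo $\m$ moves $a$ into $\overline\m$. There are at least two nonzero residues, namely $1$ and $t$, so this one can be avoided.
\end{proof}

\begin{propo}\label{prop:moves}
Let $(m,a,b)$ be unimodular, with $a\equiv1$ modulo $I$. Then a product of transvections sends it to a vector with $a=1$.
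\end{propo}

\begin{proof}
Extend the map $\alpha$ of Proposition~\ref{prop:isotropic} to $H_0$, by zero on the hyperbolic planes. Since $R$ has dimension $1$, Serre's splitting theorem gives $W^\vee=R\oplus J$ with $J$ invertible. Write $\alpha(m)=(\alpha_1,\alpha_2)$. The aim is to make $\alpha(m)$ nonzero modulo every maximal ideal. The congruence $a\equiv1$ modulo $I$ is preserved in Steps 1 to 4.

\emph{Step 1.} Choose an ordinary ideal containing each minimal prime of $R$, and apply Lemma~\ref{lem:avoid} to these ideals and their conjugates. Now $a$ is not a zero divisor in $R$.

\emph{Step 2.} Let $\cS$ be the set of maximal ideals of $R$ containing $a\bar a$. It is finite and stable under the involution. Its members are ordinary, because $a\equiv1$ modulo $\varpi$. By Lemma~\ref{lem:avoid} for $E_f$, we can assume that $b$ lies in no ideal of $\cS$. This does not change $a$.

\emph{Step 3.} Let $(v,c)$ be a parameter with $v\in H$, and let $r=a\bar a$. The transvection $E_f(rv,r\bar rc)$ fixes $a$, and fixes $b$ modulo the ideals of $\cS$. It adds $a^2\bar a\,\alpha(v)$ to $\alpha(m)$, where $\alpha(v)\in R\oplus J$ can be prescribed freely. We choose its first coordinate to be a large integer, so that $\alpha_1$ is no longer a zero divisor. The set $\mathcal T$ of maximal ideals containing the new $\alpha_1$ is finite. By the Chinese remainder theorem, we can choose the second coordinate so that $\alpha_2$ becomes nonzero modulo each ideal of $\mathcal T\setminus\cS$.

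\emph{Step 4.} Apply $E_e(v,c)$, with $v\in H$ and $\alpha(v)=(0,j)$. This changes $a$ by an element of $I$, fixes $\alpha_1$, and adds $bj$ to $\alpha_2$. Take $j\equiv0$ modulo the ideals of $\mathcal T\setminus\cS$. Modulo an ideal of $\mathcal T\cap\cS$ the element $b$ is invertible, so we can choose $j$ to make $\alpha_2$ nonzero there too.

\emph{Step 5.} Now $\alpha(m)$ is nonzero modulo every maximal ideal, so it maps $W$ onto $R$. Since $a-1\in I$, there is $w\in H$, lifting an element of $W$, with $\lambda(m,w)=a-1$. As $W$ is totally isotropic, $(w,0)$ is a parameter. The transvection $E_e(w,0)$ replaces $a$ by $1$.
\end{proof}

\subsection{Topological part}

We use three classical results.
\begin{enumerate}
\item[(A)] Every isometry of the intersection form of $\#\ell(S^2\times S^2)$ is induced by a diffeomorphism, which can be taken to fix a ball~\cite{Wal1}.
\item[(B)] Let $X_0$ be a compact connected oriented smooth $4$-manifold, with $w_2$ zero on $H_0=\pi_2(X_0)$. Let $e,f$ be the standard classes of $S^2\times S^2$. Then the transvections $E_e(w,c)$ and $E_f(w,c)$ are induced by diffeomorphisms of $X_0\,\#\,(S^2\times S^2)$ which are the identity on the boundary and on $\pi_1$. See~\cite[Thm.~1.5]{CS} and~\cite{HK}. There $c$ is required to represent the self-intersection of $w$. This follows from $c+\bar c=\lambda(w,w)$, since every skew element of $\Lambda$ has the form $y-\bar y$.
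\item[(C)] A topological $5$-dimensional $s$-cobordism with finite fundamental group, which is a product along the boundary, is a product~\cite[Thm.~7.1A]{FQ}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X_\ell=X\,\#\,\ell(S^2\times S^2)$, and define $X'_\ell$ likewise. By Proposition~\ref{prop:stable}, the map $h|_M$ extends to a homeomorphism $X_\ell\to X'_\ell$ for some $\ell$. Assuming $\ell\ge1$, we show that the same holds for $\ell-1$.

Let $S_f\subset X_\ell$ be the sphere representing $f$ in the last summand. Surgery on $S_f$ gives $X_{\ell-1}$. Pulling back a standard sphere of $X'_\ell$, we get a framed sphere $S_x\subset X_\ell$ on which surgery gives $X'_{\ell-1}$. Its class $x=(m,a,b)$ is isotropic. It is also unimodular, because $S_x$ has a dual sphere. We are free to move $S_x$ by any homeomorphism of $X_\ell$ fixing the boundary.

We have $\pi_2(X_\ell)=H\oplus\Lambda^{2\ell}$, and $\lambda$ vanishes modulo $I$ on $H$. So the image of $x$ in $\ZZ^{2\ell}$ is primitive and isotropic. The isometry group of this lattice is transitive on such vectors. By (A), we can therefore assume that $a\equiv1$ modulo $I$. By Proposition~\ref{prop:moves} and (B), we can then assume that $\lambda(x,f)=a=1$.

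Attach $3$-handles to $X_\ell\times[0,1]$ along $S_f\times\{0\}$ and $S_x\times\{1\}$. We obtain a cobordism from $X_{\ell-1}$ to $X'_{\ell-1}$, which is a product along the boundary. Both ends have the same fundamental group as the cobordism. Relative to $X_{\ell-1}$, it has one $2$-handle and one $3$-handle, with incidence number $\lambda(x,f)=1$. It is thus an $s$-cobordism, and (C) gives a homeomorphism $X_{\ell-1}\to X'_{\ell-1}$ extending $h|_M$.

By induction, $h|_M$ extends to a homeomorphism $X\to X'$. It also extends to $(N,\C)\to(N',\C')$, so we get a homeomorphism $(\CP^2,\C)\to(\CP^2,\C')$. It sends $[\C]$ to $[\C']$, hence acts trivially on $\HH_2(\CP^2)$. Such a homeomorphism is isotopic to the identity~\cite{Qui,GGHKP}.
\end{proof}

\section{Applications}

To check that a curve is abelian, we use a theorem of Nori~\cite[Prop.~3.27]{Nor}. Let $D$ and $E$ be transverse curves on a smooth projective surface $Y$, with $D$ irreducible and nodal. If $D^2$ exceeds twice the number of nodes of $D$, then the kernel of $\pi_1(Y\setminus(D\cup E))\to\pi_1(Y\setminus E)$ is abelian.

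For a singular point $P$, set $s_P=\sum_qm_q^2$, where $q$ runs over the points blown up in the minimal embedded resolution and $m_q$ is the multiplicity of the strict transform at $q$. Resolve all the singular points of $\C$ except the nodes, and take for $E$ the exceptional divisor. Nori's theorem shows that an irreducible curve with $\delta$ nodes is abelian if
\begin{equation}\label{eq:nori}
2\delta+\sum_{P\text{ not a node}}s_P<d^2 .
\end{equation}

\subsection{The bound $d^2/3$}

\begin{thm}\label{thm:third}
Let $\C$ be an irreducible curve of degree $d\ge18$ with $\mu(\C)<d^2/3$. Then every irreducible curve with the same combinatorics is isotopic to $\C$.

On the other hand, for every $d$ divisible by $6$ there is a Zariski pair of irreducible curves of degree $d$ with total Milnor number $d^2/3$.
\end{thm}

We need two local estimates.

\begin{lem}\label{lem:local}
For every singular point $P$ and every $k$, we have $n_P^+(k)+n_P^0(k)\le\mu_P/2$. If $P$ is not a node, then $s_P\le3\mu_P$.
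\end{lem}

\begin{proof}
The Levine--Tristram form is the intersection form on the $\zeta$-eigenspace of the cyclic cover of $B_P$ branched along a Milnor fibre~\cite{Vir}. The germ deforms to a curve with $\delta_P$ nodes. So this cover contains $\delta_P$ disjoint copies of the corresponding cover for a node, and each one contributes a negative class. Hence $n_P^-(k)\ge\delta_P\ge\mu_P/2$, which is the first claim.

If $P$ has multiplicity $2$, then $s_P=2\mu_P+2$, which is at most $3\mu_P$ unless $P$ is a node. Suppose that $P$ has multiplicity $m\ge3$. From $2\delta_P=\sum_qm_q(m_q-1)$ we get
\[
3\mu_P-s_P=\sum_qm_q(2m_q-3)-3r_P+3 .
\]
The terms with $m_q\ge2$ are positive and those with $m_q=1$ equal $-1$. Consider a branch of multiplicity $m'$, at the first infinitely near point where it is smooth and separated from the other branches. It meets each exceptional curve there with multiplicity at most $m'$, so at most $m'$ further blow-ups are needed. There are thus at most $m$ terms with $m_q=1$. Since $r_P\le m$,
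\[
3\mu_P-s_P\ge m(2m-3)-m-3m+3=(2m-1)(m-3)\ge0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
By Lemma~\ref{lem:local}, the left side of~\eqref{eq:nori} is at most $3\mu(\C)<d^2$. So all irreducible curves with this combinatorics are abelian. Using $\delta_P\le\mu_P$, $\nu_P\le\mu_P$, $d-1\le k(d-k)\le d^2/4$ and Lemma~\ref{lem:local}, we find
\begin{align*}
g&\ge\tbinom{d-1}{2}-\mu(\C)>\tfrac16d^2-\tfrac32d+1,\\
\chi-\textstyle\sum_P\nu_P&\ge d^2-3d+3-2\mu(\C)>\tfrac13d^2-3d+3,\\
b_-(k)&\ge\tbinom{d-1}{2}+d-1-\mu(\C)>\tfrac16d^2-\tfrac12d,\\
b_+(k)&\ge\tbinom{d-1}{2}+1-\tfrac14d^2-\tfrac12\mu(\C)>\tfrac1{12}d^2-\tfrac32d+2 .
\end{align*}
For $d\ge18$ the combinatorics is therefore flexible, and Theorem~\ref{thm:main} applies.

The second statement is a known construction, see~\cite{Oka}; we recall it. Pull back Zariski's two sextics by $[x:y:z]\mapsto[x^p:y^p:z^p]$, in generic coordinates. The resulting curves have degree $d=6p$ and exactly $6p^2$ cusps, so they are irreducible with total Milnor number $d^2/3$. The first has an equation $A^3+B^2=0$, so its group maps onto $\ZZ/2*\ZZ/3$. For the second, the union of the abelian sextic with the coordinate triangle has an abelian group~\cite{OS}. The group of the pull-back is a quotient of a subgroup of it, so it is abelian.
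\end{proof}

\begin{rmk}
Irreducibility is essential. A smooth curve of degree $d-3$ with three total inflectional tangents has total Milnor number $6(d-3)$, and the linking invariant finds Zariski pairs among such curves~\cite{GM,ACM}.
\end{rmk}

Greuel, Lossen and Shustin~\cite{GLS} found degrees $d>6p$ for which the family of irreducible curves with $6p^2$ cusps has irreducible components of different dimensions. An example is $d=91$, with $1350$ cusps. Here $\mu(\C)=12p^2<d^2/3$, and we obtain the following answer to the question raised in~\cite{RS} about these curves.

\begin{cor}
In each of these families, all the curves are isotopic.
\end{cor}

\subsection{Curves with nodes and cusps}

For the class of curves studied by Zariski, no bound on the number of singular points is needed.

\begin{thm}
Two irreducible abelian curves of degree $d\ge64$ and genus at least $3$, whose singularities are $\delta$ nodes and $\kappa$ ordinary cusps, are isotopic.
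\end{thm}

\begin{proof}
For even $d\ge6$, Miyaoka's inequality for the double plane gives $9\delta+16\kappa\le d(5d-6)$, see~\cite{Hir}. For odd $d$ we apply it after adding a generic line. In both cases,
\[
9\delta+16\kappa\le5d(d-1).
\]
It follows that
\[
\chi-\textstyle\sum_P\nu_P\ge d^2-3d+3-\delta-3\kappa\ge\tfrac1{16}d(d-33)+3,
\]
which gives (F2).

The triple $(n^+,n^-,n^0)$ is $(0,1,0)$ for a node. For a cusp it is $(1,1,0)$ if $k<d/6$, it is $(0,1,1)$ if $k=d/6$, and it is $(0,2,0)$ if $d/6<k\le d/2$. By symmetry we can assume $k\le d/2$.

If $k>d/6$, then $b_+(k)\ge\frac14d^2-\frac32d+2$. If $k\le d/6$, then $k(d-k)\le\frac5{36}d^2$, and
\[
b_+(k)\ge\tfrac{13}{36}d^2-\tfrac32d+2-\kappa\ge\tfrac7{144}d^2-\tfrac{19}{16}d+2 .
\]
If $k<d/6$, then $b_-(k)=g+k(d-k)$. If $k\ge d/6$, then
\[
b_-(k)\ge\tfrac{23}{36}d^2-\tfrac32d+1-\delta-2\kappa\ge\tfrac1{72}d(d-63)+1 .
\]
For $d\ge64$ all these bounds exceed $1$. This gives (F3), and Theorem~\ref{thm:main} applies.
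\end{proof}

\subsection{Curves with three higher cusps}

Consider the irreducible curves of degree $2n$ whose singularities are three points of type $u^n+v^{n+1}=0$. They are the Cremona transforms of smooth curves of degree $n$ with three total inflectional tangents. Artal, Cogolludo and Mart\'in-Morales~\cite{ACM} showed that their family has $\lfloor n/2\rfloor+1$ connected components. They separate these components by a linking invariant, after adding the three lines joining the singular points. What happens without the lines was left open, see~\cite[Question~4.1]{ACM} and~\cite{RS}. Here $\mu(\C)=3n(n-1)$ is close to $3d^2/4$, far above the bound of Theorem~\ref{thm:third}.

\begin{thm}
For each $n\ge6$, all these curves are isotopic.
\end{thm}

\begin{proof}
We have $s_P=n(n+1)$, so~\eqref{eq:nori} holds and the curves are abelian. We also have $g=\binom{n-1}{2}$, $\chi=n^2-3n+3$ and $\nu_P\le1$. This gives (F1) and (F2).

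Let $A(k)$ be the number of pairs of positive integers $(i,j)$ with $\frac in+\frac j{n+1}\le\frac k{2n}$. The formula for the signatures of torus knots~\cite{Lit} gives $n_P^+(k)+n_P^0(k)=A(k)+A(2n-k)$. Hence
\[
b_+(k)=\varphi(k)+\varphi(2n-k),\qquad\text{where }\ \varphi(k)=\tbinom{k-1}{2}-3A(k).
\]
The pairs counted by $A(2l)$ are those with $i+j\le l$. For $A(2l+1)$ we must add those with $i+j=l+1$ and $j>n/2$. Therefore
\[
\varphi(2l)=\tbinom{l-1}{2},\qquad \varphi(2l+1)=\tbinom{l+1}{2}-3\max\big(0,\,l-\lfloor n/2\rfloor\big).
\]
For $n\ge6$ we get $b_+(2l)=\binom{l-1}{2}+\binom{n-l-1}{2}\ge2$. We also get $\varphi(2l+1)\ge l$, so $b_+(2l+1)\ge n-1$. In both cases $b_+(k)\le\binom n2$. Finally $b_+(k)+b_-(k)\ge\chi-3=n^2-3n$, so $b_-(k)\ge n(n-5)/2\ge3$. This gives (F3), and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
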